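# A finitely presented nil algebra of Gelfand–Kirillov dimension two over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite set of quadratic relations which, over every field, defines an infinite-dimensional nil algebra of Gelfand–Kirillov dimension two. No smaller dimension is possible. Without finite presentation, we obtain over every field two-generated nil algebras with growth arbitrarily close to quadratic, and of every Gelfand–Kirillov dimension in $[2,\infty)$.

## 1. Introduction

Golod [Go] constructed finitely generated infinite-dimensional nil algebras. Such an algebra has Gelfand–Kirillov (GK) dimension at least two. Indeed, by Bergman's gap theorem [KL, Theorem 2.5] and [SSW], a finitely generated algebra of smaller dimension satisfies a polynomial identity, and finitely generated nil PI algebras are nilpotent [Ro].

To my knowledge, the best previous results are the following.

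* **Countable fields.** Lenagan and Smoktunowicz [LS] obtained GK dimension at most 20. Lenagan, Smoktunowicz and Young [LSY] lowered the bound to 3.
* **Arbitrary fields.** Bell and Young [BY] obtained growth at most $n^{\omega(n)}$ for any prescribed increasing $\omega(n)\to\infty$; see also [GZ]. No example of polynomial growth was known over an uncountable field.
* **Dimension two.** Jacobson radical examples exist over certain countable fields [SB, SY]. No nil example was known over any field.
* **Finite presentation.** A recent preprint of OpenAI [OAI] constructs a finitely presented infinite-dimensional nil algebra over $\mathbb F_2$. Its cancellation argument uses characteristic two, and its main theorems do not address growth.

The last section of [LSY] asks separately about uncountable fields, dimension two, and finite presentation. One algebra answers all three questions.

**Theorem A.** *There are a finite alphabet and a finite set of relations of the forms $ab=0$ and $ab=\pm cd$, with $a,b,c,d$ letters, such that over every field $K$ the resulting graded algebra $A=K\oplus A_+$ has the following properties.*

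1. *$A$ is infinite-dimensional.*
2. *$A_+$ is nil. More generally, $\operatorname{Mat}_r(R\otimes A_+)$ is nil for every $r$ and every commutative $K$-algebra $R$.*
3. *$\dim A_{\le n}\le n^2\,2^{O(\sqrt{\log n}\,(\log\log n)^2)}$. Consequently $\operatorname{GKdim}A=2$.*

**Theorem B.** *Let $K$ be any field. There is a two-generated graded $K$-algebra $B$ with properties 1 and 2, and with whichever of the following is prescribed:*

* *(i) $\dim B_n\le n\,\omega(n)$ for all large $n$, for a given function $\omega(n)\to\infty$;*
* *(ii) $\operatorname{GKdim}B=\delta$, for a given real number $\delta\ge2$.*

Thus, over every field, the finite GK dimensions of finitely generated nil algebras are exactly $0$ and the real numbers $\ge2$. The theorems also answer Questions 1, 2 and 4 of [BY]. We do not decide whether exactly quadratic growth is possible.

**Method and credit.** The source of nilpotence is the polynomial identities of matrix algebras. One identity handles all matrices of a given size, so the field need not be enumerated. Theorem B inserts these identities into a dual form of the block construction of [LS].

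Theorem A uses a sequence of quadratic algebras, each simulating the next. This follows the fixed-point method of Durand, Romashchenko and Shen [DRS]. The scheme of passing a matrix up such a hierarchy until a cancellation kills it is used in [OAI]. Here we introduce a *sliding product* of quadratic algebras. It gives a cancellation valid in every characteristic, and very long delays at very little cost in growth. No result of [DRS] or [OAI] is assumed.

## 2. Two lemmas on nilpotence

Logarithms are to base 2, and tensor products are over $K$. A *graded algebra* is a quotient of the path algebra of a finite quiver by a homogeneous ideal in positive degrees. Paths compose from left to right, and vertices are identified with their idempotents. Put $\gamma_A(x)=\dim A_{\le x}$.

Call $A$ **$(r,d)$-nil** if every element of $\operatorname{Mat}_r(R)\otimes(A_1\oplus\dots\oplus A_d)$ is nilpotent, for every commutative unital $K$-algebra $R$.

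We repeatedly use the following fact. An element $f$ is nilpotent if and only if $1-tf$ is invertible after adjoining a central polynomial variable $t$.

**Lemma 1.** *If $A$ is $(r,1)$-nil for all $r$, then it is $(r,d)$-nil for all $r,d$.*

*Proof.* This is Higman's linearization. Let $f$ be a matrix over $R\otimes A_+$. If $f=g+uv$, with $u$ a column and $v$ a row, then $1-f$ is invertible if and only if
$$1-\begin{pmatrix}g&u\\v&0\end{pmatrix}$$
is invertible. Splitting monomials of degree at least two in this way, we reach a matrix over $R\otimes A_1$, which is nilpotent. So $1-f$ is invertible. Now apply this to $tf$ over $R[t]$. ∎

Suppose that a set $S$ of vertices of $A$, called *gates*, has been chosen. A path with successive vertices $p_0,\dots,p_n$ has a *$d$-window* if $d$ consecutive terms of $p_1,\dots,p_{n-1}$ are gates.

**Lemma 2.** *Let $e$ be the sum of the gates, and let $D$ be a one-vertex graded algebra. Suppose that:*

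* *all sufficiently long paths with no $d$-window are zero in $A$;*
* *there is an injective homomorphism $\pi:eAe\to\operatorname{Mat}_{|S|}(D)$ such that elements of $\pi(eA_+e)$ have strictly upper triangular degree-zero part;*
* *$\pi$ sends gate-to-gate paths with no $d$-window into $\operatorname{Mat}_{|S|}(D_{\le d'})$.*

*If $D$ is $(r|S|,d')$-nil, then $A$ is $(r,d)$-nil.*

*Proof.* Let $f\in\operatorname{Mat}_r(R)\otimes(A_1\oplus\dots\oplus A_d)$ and $\bar e=1-e$. A path that is cut at non-gates into pieces of length at most $d$ has no $d$-window. Hence $\bar ef\bar e$ is nilpotent, and
$$g=\sum_{n\ge0}ef(\bar ef)^ne$$
is a finite combination of gate-to-gate paths with no $d$-window.

Write $\pi(g)=g_0+g_1$, where $g_0$ has degree zero and $g_1$ has degrees $1,\dots,d'$. Then $g_0$ is nilpotent, and
$$1-t\pi(g)=(1-tg_0)\bigl(1-(1-tg_0)^{-1}tg_1\bigr)$$
is invertible by the hypothesis on $D$. So $\pi(g)$, and hence $g$, is nilpotent.

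The element $e-g$ is the Schur complement of the invertible corner $\bar e(1-f)\bar e$ in $1-f$. Therefore $1-f$ is invertible. Now apply this to $tf$ over $R[t]$. ∎

## 3. Proof of Theorem B

This section is not needed for Theorem A, but it shows the mechanism in its simplest form.

Let $F=K\langle x,y\rangle$, with the bilinear form for which the words are orthonormal. Given a homogeneous $w\in F$ and words $a,b$, call
$$\sum_{\text{words }c}\langle w,acb\rangle\,c$$
a *slice* of $w$ at position $|a|$. If a graded subspace $C$ is closed under slices, then $C^\perp$ is an ideal, and $B=F/C^\perp$ satisfies $\dim B_n=\dim C_n$.

The *width* of $w$ is its largest rank as a tensor in $F_i\otimes F_{\deg w-i}$, as $i$ varies (compare [Ni]). Width is subadditive. The width of a product is at most the largest width of a factor. The slices of $w$ of a given degree and position span a space of dimension at most the square of its width.

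**Construction.** Given nonzero homogeneous $Y_0,Y_1,\ldots\in F$, put $W_k=x^{1+\deg Y_k}\,y\,Y_k\,y$ and
$$u_0=x,\quad v_0=y,\qquad u_{k+1}=W_k(u_k,v_k)\,u_k,\quad v_{k+1}=W_k(u_k,v_k)\,v_k .$$
Let $n_k=\deg u_k=\deg v_k$ and $q_k=n_{k+1}/n_k=2\deg Y_k+4$.

Write a bar for the lexicographically largest word of a homogeneous polynomial, with $x<y$. By induction, $u_k,v_k\neq0$, we have $\bar u_k<\bar v_k$, and the largest word of $w(u_k,v_k)$ is $\bar w(\bar u_k,\bar v_k)$.

Let $C$ be spanned by the slices of all the $u_k$, and put $B=F/C^\perp$. This algebra is infinite-dimensional. For $m\ge k$, the polynomial $u_m$ has $u_k$ as a factor and is a polynomial in $u_k,v_k$. So, for every $k$, the space $C$ lies in the span of the slices of products of $u_k$ and $v_k$.

**Nilpotence.** An *ordinary step* takes $Y_k=1$. For each $r\ge1$, in increasing order, we make one *identity step*, taking for $Y_k$ the standard polynomial
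$$\mathrm{St}_{2r}(xy^{2r-1},x^2y^{2r-2},\dots,x^{2r}).$$
It is nonzero because its arguments are distinct words of equal length.

By the Amitsur–Levitzki theorem [Ro], $u_{k+1}$ and $v_{k+1}$ then vanish identically on $\operatorname{Mat}_r(R)$. So does every $w\in C_n$ with $n\ge2n_{k+1}$, since it is a sum of terms having $u_{k+1}$ or $v_{k+1}$ as a factor.

Let $f=a\otimes x+b\otimes y$ with $a,b\in\operatorname{Mat}_r(R)$. The pairing of $f^n$ with $w$ is $w(a,b)=0$. Hence $f^n=0$ over $B$, and Lemma 1 gives property 2.

**Proof of (i).** Let $b_k$ be the larger of the widths of $u_k$ and $v_k$. If $n_{k-1}<n\le n_k$, a slice of degree $n$ fits inside one of the four products of two factors from $\{u_k,v_k\}$, at one of $n_k$ positions. Therefore
$$\dim B_n\le4n_kb_k^2\le4q_{k-1}b_k^2\,n. \tag{1}$$
A step in which $Y_k$ is a word does not increase the width. So if $r$ identity steps precede level $k$, then $4q_{k-1}b_k^2\le c_r$, where $c_r$ depends only on $r$. Make the $r$-th identity step at a level $m$ so large that $\omega(n)\ge c_r$ for all $n>n_m$. This proves (i), and also (ii) for $\delta=2$.

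**Proof of (ii).** Let $\varepsilon=\delta-2>0$. Proceed as above with $\omega=\log$, but also make infinitely many steps in which $Y_k$ is the concatenation of all words of length $j=\lceil\varepsilon\log n_k\rceil\ge6$. For these steps $q_k=n_k^{\varepsilon+o(1)}$, so (1) gives $\dim B_n\le n^{1+\varepsilon+o(1)}$.

For the lower bound, we claim that a factor of length at least $4n_k$ of a product of $\bar u_k,\bar v_k$ determines its starting position modulo $n_k$. This follows by induction on $k$: in a product of the words $\bar W_kx$ and $\bar W_ky$, the word $x^{1+\deg Y_k}y$ occurs only where one of them begins.

Every factor of $\bar u_{k+1}$ is the largest word of a slice of $u_{k+1}$. At one of the new steps, $\bar u_{k+1}$ contains every product of $j$ words from $\{\bar u_k,\bar v_k\}$. Counting positions and complete blocks gives
$$\dim B_n\ge n_k2^{j-3}\qquad\text{for }(j-2)n_k<n\le(j-1)n_k.$$
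Thus $\gamma_B(jn_k)\ge n_k^{2+\varepsilon}/8$, and $\operatorname{GKdim}B=\delta$. ∎

## 4. Rule algebras and the sliding product

A *rule* on a finite quiver is a function $\Phi$ assigning to each path $ab$ of length two either $0$ or $\pm cd$, where $cd$ is a path with the same endpoints. The associated *rule algebra* has the relations $ab=\Phi(ab)$. Where no value is specified, we take $\Phi(ab)=ab$.

If $A$ is a rule algebra, then $A^\flat=K\oplus A_+$ is a one-vertex rule algebra: send noncomposable pairs to zero. It is $(r,d)$-nil exactly when $A$ is.

We shall construct rule algebras $A_k$ such that $A_k$ simulates a product $P\star A_{k+1}^\flat$. The factor $P$, which depends on $k$, is a "clock" that stretches lengths enormously and makes all sufficiently small matrices nilpotent.

Let $P,Q$ be rule algebras. Suppose that some arrows of $P$ are *marked*, and that the relations of $P$ are homogeneous in the number $\mu$ of marked arrows. The **sliding product** $P\star Q$ has vertices $(p,h,q)$, where $p,q$ are vertices of $P,Q$ and the *height* $h$ lies in $\{0,1,2\}$. Arrows $x:p\to p'$ of $P$ and $y:q\to q'$ of $Q$ give arrows
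$$(p,h,q)\xrightarrow{\,x\,}(p',h+\mu(x),q),\qquad (p,h,q)\xrightarrow{\,y\,}(p,h-1,q'),$$
whenever the heights lie in $\{0,1,2\}$.

On two arrows from the same factor, use the rule of that factor. This makes sense because the height changes monotonically along such a pair. On a mixed pair, interchange the two arrows if the result is a path.

**Lemma 3.** *Projecting paths to the two factors induces isomorphisms, compatible with multiplication,*
$$(p,h,q)\,(P\star Q)\,(p',h',q')\;\cong\bigoplus_{i-j=h'-h}(pPp')^{[i]}\otimes qQ_jq',$$
*where $[i]$ denotes the span of the paths with $i$ marks.*

*Proof.* Consider a sequence of rises and a sequence of falls, one with steps of size at most 1 and the other with steps of size at most 2. If the initial and final heights lie in $\{0,1,2\}$, the two sequences can be interleaved without leaving this set. Indeed, if the next step of the small-step sequence is blocked, we are at an end of the interval, and the next step of the other sequence is possible. Once either sequence is exhausted, the remaining motion is monotone.

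Hence every pair of paths $(w_P,w_Q)$ with $\mu(w_P)-|w_Q|=h'-h$ has an interleaving that is a path. Treating two consecutive arrows as one step, we can also keep any one prescribed consecutive pair of $w_P$, or of $w_Q$, adjacent.

All these interleavings are equal modulo the mixed relations. To see this, interchange a $P$-arrow with a following $Q$-arrow whenever the pair starts at positive height. The process ends at the unique interleaving that takes the next $Q$-arrow as soon as the height is positive.

So, modulo the mixed relations, the pairs $(w_P,w_Q)$ form a basis. By the adjacency statement, the remaining relations impose exactly the relations of $P$ and $Q$ on the two coordinates. ∎

## 5. The clock

### 5.1. Counters

Let $Z_b$ be the one-vertex algebra with letters $0,\dots,b-1$, in which the product of the letters $i,j$ vanishes unless $j\equiv i+1\pmod b$. Mark the letter $b-1$. Let $Z'_N$ have letters $0,\dots,N-1$, with the product of $i,j$ vanishing unless $j=i+1$ as integers. For $T\ge2$, put
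$$C(b,N,T)=Z_b\star\bigl(Z_b\star(\cdots\star(Z_b\star Z'_N)\cdots)\bigr),$$
with $T$ factors. We call the factors *colours* $1,\dots,T$.

The vertices are the vectors $h\in\{0,1,2\}^{T-1}$. An arrow of colour $t$ lowers $h_1,\dots,h_{t-1}$ by one and, if marked, raises $h_t$ by one. By Lemma 3, the paths from $h$ to $h'$ span a space with basis the tuples $(w_1,\dots,w_T)$ of nonzero, possibly empty, words satisfying
$$h'_t-h_t=\mu(w_t)-m_{t+1}\quad(t<T),\qquad\text{where } m_t=|w_t|+\dots+|w_T|. \tag{2}$$
The algebra is finite-dimensional, since $|w_T|\le N$ and $|w_t|<b(m_{t+1}+3)$ for $t<T$.

To *close* the counter, add an entrance vertex with an arrow $\mathsf{in}$ to $\mathbf1=(1,\dots,1)$, and an exit vertex with an arrow $\mathsf{out}$ from $\mathbf1$. Impose the following relations, where $x$ is an arrow of the counter:

* $\mathsf{in}\cdot\mathsf{out}=0$;
* $\mathsf{in}\cdot x=0$ unless $x$ is the first letter of its colour;
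* $x\cdot\mathsf{out}=0$ unless $x$ is the last letter of its colour.

A *passage* is a path from the entrance to the exit.

Every letter occurs on an arrow starting at $\mathbf1$. So in a basis tuple starting at $\mathbf1$, the first letter of any $w_t$ can be moved to the front, because the remaining tuple again satisfies (2). The same holds at the other end. The new relations therefore kill exactly the empty passage and those tuples in which some $w_t$ begins or ends with a forbidden letter.

In a surviving passage $\mu(w_t)=m_{t+1}$. If $w_T$ were empty, all the words would be empty, by descending induction. Hence **the passages span a one-dimensional space**, given by
$$w_T=0\,1\cdots(N-1),\qquad w_t=\bigl(0\,1\cdots(b-1)\bigr)^{m_{t+1}}\quad(t<T).$$
The nonzero passages have length $2+N(b+1)^{T-1}$.

### 5.2. The delay and the alternator

Fix $T\ge2$. The *delay* $G_T$ is the closed counter $C(2^T,2^T,T)$. Its nonzero passages have length at least $2^{T^2}$.

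To construct the *alternator* $E_T$, start with the closed counter $C(4,T,2)$. Its passage has $w_1=(0123)^T$ and $w_2=0\,1\cdots(T-1)$. Call the letters $0,2$ of colour 1 *slots*, and call all letters of colour 2 *tokens*. The passage contains $2T$ slots and $T$ tokens.

Replace each slot or token $x$ by $3T$ labelled copies $x^a$, where $1\le a\le3T$. The zero relations ignore labels, and interchanged letters carry their labels with them. By the argument of §5.1, the passages now have a basis indexed by all labellings of these $3T$ occurrences.

Slots are unmarked, so an adjacent slot $x$ and token $y$ can always be interchanged. Keep the rule $x^ay^b\mapsto y^bx^a$, but change the opposite rule to
$$y^bx^a\mapsto-x^by^a\quad(a\ne b),\qquad y^ax^a\mapsto0.$$
This defines $E_T$. The additional relations say exactly that a passage is alternating in the labels of any slot and token that can be made adjacent.

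The $j$-th token can be placed next to either slot of the $j$-th copy of $0123$. If $j<T$, it can also be placed next to either slot of the following copy. These adjacencies form a connected graph on the $3T$ occurrences, so the corresponding transpositions generate the symmetric group. The space of passages is therefore $\bigwedge^{3T}K^{3T}$. **It is one-dimensional, and a passage is alternating in all its labels.**

### 5.3. Assembling the clock

The *clock* $P_T$ has three distinguished vertices $p_0,p_1,p_2$. It consists of an arrow $z:p_0\to p_1$, a copy of $G_T$ with entrance $p_1$ and exit $p_2$, and a copy of $E_T$ with entrance $p_2$ and exit $p_0$. From now on, **only $z$ is marked**.

No relation has a distinguished vertex in the middle. Cutting paths at these vertices thus decomposes $P_T$ into tensor products of spaces of paths in its three parts. In particular:

* the corner of $P_T$ on $p_0,p_1$ is the path algebra of the two-cycle formed by $z$ and a fixed nonzero path $\zeta:p_1\to p_0$ with no marks;
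* the number of marks in a nonzero path tends to infinity with its length.

Let $\Lambda=|z\zeta|$. Then $\Lambda\ge2^{T^2}$.

**Lemma 4.** *Put $\nu=\min(n+1,\Lambda)$. The paths in $P_T$ of length at most $n$ with exactly $i$ marks span a space of dimension at most $2^{O(T\log T)}\nu^2$. This space is zero if $i>n/\Lambda+1$.*

*Proof.* The last statement holds because successive marks in a nonzero path are $\Lambda$ apart.

First count the basis tuples of length at most $n$ inside the delay. Put $b=2^T\ge4$. By (2), $m_{t+1}\le m_t/b+3$, and so $m_t\le n/b^{t-1}+4$. At most
$$J=\min\bigl(T,\lceil\log_b(n+1)\rceil+4\bigr)$$
of the words $w_t$ are therefore nonempty. Note that $b^J\le b^5\nu$.

A tuple is determined by its endpoints, the set of colours with nonempty words, and the first and last letters of those words. Indeed, these data determine $w_T$. Descending in $t$, equation (2) then determines $\mu(w_t)$, and hence $w_t$. The number of tuples is thus at most
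$$9^T\,2^T\,b^{2J}\le2^{O(T)}\nu^2.$$
For tuples that can follow $\mathsf{in}$, the first letters are forced, which leaves at most $2^{O(T)}\nu$ possibilities. The same bound holds for tuples that can precede $\mathsf{out}$.

The alternator has $O(T^2)$ arrows, and its nonzero paths have length $O(T)$. Its total dimension is therefore $2^{O(T\log T)}$.

A path that avoids the distinguished vertices lies inside the delay or the alternator. Any other path consists of a final segment in one part, a path between distinguished vertices, and an initial segment in one part; the segments may be empty. For fixed $i$, the middle paths span a space of dimension at most 9. The bound follows. ∎

**Proposition 5.** *Let $Q$ be a one-vertex rule algebra, and let $D=P_T\star Q$.*

* *(a) If $Q_m\ne0$, then $D_m\ne0$.*
* *(b) $\gamma_D(n)\le2^{O(T\log T)}\min(n+1,\Lambda)^2\,\gamma_Q(n/\Lambda+3)$, with an absolute implied constant.*
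* *(c) If $Q$ is $(6r,4)$-nil, then $D$ is $(r,2)$-nil.*
* *(d) If $T>2000r^2+2$, then $D$ is $(r,2)$-nil, whatever $Q$ is.*

*Proof.* (a) By Lemma 3, $(z\zeta)^m\otimes Q_m$ is a nonzero subspace of $D$ in degree at least $m$. Subpaths of nonzero paths are nonzero.

(b) Combine Lemmas 3 and 4. There are nine pairs of heights, and $j\le i+2$.

(c) Apply Lemma 2 with $d=2$ and the six gates
$$(p_1,0)<(p_0,0)<(p_1,1)<(p_0,1)<(p_1,2)<(p_0,2).$$
Between two gates, each first tensor factor in Lemma 3 is either zero or spanned by a single word in $z,\zeta$. Dropping that word gives an injective homomorphism to $\operatorname{Mat}_6(Q)$. Both $z$ and $\zeta$ move upward in the displayed order, which gives strict triangularity.

Any occurrence of $z$ other than as the first or last arrow gives a 2-window. So a path with no 2-window has at most two marks, and hence at most four $Q$-arrows. If it is nonzero, its length is bounded. Lemma 2 applies with $d'=4$.

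(d) Write $f=\sum_uc(u)\otimes u$, where $u$ runs over the paths of length one or two and $c(u)\in\operatorname{Mat}_r(R)$. Then
$$f^n=\sum c(u_1)\cdots c(u_n)\otimes u_1\cdots u_n.$$
Call the $u_i$ *pieces*. The *shape* of a piece is obtained by erasing the labels of any slots of $P_T$ in it. We show that, for large $n$, the terms with a fixed sequence of shapes sum to zero.

We may assume that one of the corresponding paths is nonzero. For large $n$ it contains two marks, so its projection to $P_T$ contains a complete passage through the alternator. Fix one such passage. No mark occurs during it, so at most two $Q$-arrows are interleaved with it.

The $2T$ slots of the passage lie in distinct pieces, since a letter $1$ or $3$ separates successive slots. At most $T+2$ of these pieces contain a token or a $Q$-arrow. This leaves at least $T-2$ pieces whose arrows lie over $\mathsf{in}$, $\mathsf{out}$, or colour 1 of the alternator. Ignoring labels, there are at most $3(2+4\cdot3)=42$ such arrows of $D$. So these pieces have at most $42+42^2<2000$ shapes, and some $r^2+1$ of them have the same shape.

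Fix all other labels. Let $c_a$ be the coefficient of the piece with this shape and with label $a$. The remaining sum has the form
$$\sum_{a_0,\dots,a_{r^2}}X_0c_{a_0}X_1c_{a_1}\cdots c_{a_{r^2}}X_{r^2+1}\otimes w(a_0,\dots,a_{r^2}),$$
with fixed matrices $X_i$. By §5.2 and Lemma 3, $w$ is alternating. After collecting terms with the same set of labels, each coefficient is a Capelli expression
$$\sum_\sigma\operatorname{sgn}(\sigma)\,X_0c_{a_{\sigma(0)}}X_1\cdots c_{a_{\sigma(r^2)}}X_{r^2+1}.$$
This is an alternating $R$-multilinear function of $r^2+1$ elements of a free module of rank $r^2$. It is therefore zero. ∎

## 6. Simulating a rule

A *machine* is a deterministic one-tape Turing machine, with finite tape alphabet $\Gamma\supseteq\{0,1\}$, that works within the cells occupied by its input. The input has even length, and the head starts on the last cell of its left half. The machine senses the two end cells and moves one cell left or right at each step. Its halting states are $+$, $-$ and *reject*.

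Let $\Phi$ be a one-vertex rule on the alphabet $\{0,1\}^s$. A machine *computes $\Phi$ in time $\tau$* if it halts within $\tau$ steps on every input in $\Gamma^{2s+6}$, as follows. On input $a0^6b$ with $\Phi(ab)=\pm cd$, it halts on its starting cell, in state $\pm$, with tape $c0^6d$. It rejects all other inputs.

For any machine $\mathcal M$ and any $s,\tau\ge1$, we now define a rule algebra $\operatorname{Sim}(\mathcal M,s,\tau)$.

Put $\ell=s+6$. Cell $j$ lies between positions $j-1$ and $j$. It is a *data cell* if $j$ is congruent modulo $\ell$ to one of $4,\dots,\ell-3$. Thus zones of $s$ data cells alternate with gaps of six cells. The machine's tape will occupy cells $4,\dots,2\ell-3$, and its starting cell is $\ell$.

**Vertices.** There are *idle* vertices $o_j$ for $j\in\mathbb Z/\ell$, and *busy* vertices $\lambda_j,\rho_j$ for $4\le j\le2\ell-4$. Put $\lambda_3=o_3$ and $\rho_{2\ell-3}=o_{-3}$.

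**Arrows.** In the table, $g\in\Gamma$, $q$ is a state, and $0\le t\le\tau$.

| Arrow | Endpoints | Range |
|---|---|---|
| $\mathsf I_j(g)$ | $o_{j-1}\to o_j$ | $j\in\mathbb Z/\ell$; $g\in\{0,1\}$ on data cells, $g=0$ otherwise |
| $\mathsf L_j(g)$ | $\lambda_{j-1}\to\lambda_j$ | $4\le j\le2\ell-4$ |
| $\mathsf R_j(g)$ | $\rho_{j-1}\to\rho_j$ | $5\le j\le2\ell-3$ |
| $\mathsf H_j(g,q,t)$ | $\lambda_{j-1}\to\rho_j$ | $4\le j\le2\ell-3$ |
| $\mathsf U_j(g)$ | $\lambda_{j-1}\to o_j$ | $5\le j\le\ell$ |
| $\mathsf V_j(g)$ | $o_{j-1}\to\rho_j$ | $\ell+1\le j\le2\ell-4$ |

The arrow $\mathsf H$ is the head, and $\mathsf L,\mathsf R$ are tape cells on its two sides. The arrows $\mathsf U,\mathsf V$ sweep outward and return the tape to idle form. Interpret $\mathsf I_j(g)$ as zero when $g$ is not allowed, and put $\mathsf U_4=\mathsf I_4$ and $\mathsf V_{2\ell-3}=\mathsf I_{2\ell-3}$.

**Rules.**

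(S1) Suppose that $t<\tau$ and that the machine, reading $g$ on cell $j$ in state $q$, writes $g'$ and enters state $q'$. According as it moves right or left, set
$$\mathsf H_j(g,q,t)\,\mathsf R_{j+1}(g_1)\mapsto\mathsf L_j(g')\,\mathsf H_{j+1}(g_1,q',t+1)$$
or
$$\mathsf L_{j-1}(g_1)\,\mathsf H_j(g,q,t)\mapsto\mathsf H_{j-1}(g_1,q',t+1)\,\mathsf R_j(g').$$

(S2) $\mathsf H_\ell(g,\pm,t)\,\mathsf R_{\ell+1}(g_1)\mapsto\pm\,\mathsf U_\ell(g)\,\mathsf V_{\ell+1}(g_1)$.

(S3) For every head arrow not covered by (S1) or (S2), send all pairs $\mathsf H_j\mathsf R_{j+1}$ to zero. If $j=2\ell-3$, use the pairs $\mathsf L_{j-1}\mathsf H_j$ instead.

(S4) $\mathsf L_{j-1}(g)\,\mathsf U_j(g_1)\mapsto\mathsf U_{j-1}(g)\,\mathsf I_j(g_1)$ and $\mathsf V_j(g)\,\mathsf R_{j+1}(g_1)\mapsto\mathsf I_j(g)\,\mathsf V_{j+1}(g_1)$.

(S5) $\mathsf U_\ell(g)\,\mathsf V_{\ell+1}(g_1)\mapsto\mathsf H_\ell(g,q_{\rm start},0)\,\mathsf R_{\ell+1}(g_1)$.

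**Proposition 6.** *Let $D$ be a one-vertex rule algebra on $\{0,1\}^s$ whose rule $\Phi$ is computed by $\mathcal M$ in time $\tau\le2^s$. Let $A=\operatorname{Sim}(\mathcal M,s,\tau)$.*

* *(a) If $D_m\ne0$, then $A_{m\ell}\ne0$.*
* *(b) $\gamma_A(n)\le2^{O(s)}\gamma_D(n)$, with implied constant depending only on $\mathcal M$.*
* *(c) If $D$ is $(7r,2)$-nil, then $A$ is $(r,4)$-nil.*

*Proof.* **Normal forms.** First impose only (S1)–(S4). Cut a path between idle vertices at all its idle vertices. This factors it uniquely into $\mathsf I$-arrows and *excursions* of the forms
$$\mathsf L\cdots\mathsf L\,\mathsf H\,\mathsf R\cdots\mathsf R,\qquad\mathsf L\cdots\mathsf L\,\mathsf U,\qquad\mathsf V\,\mathsf R\cdots\mathsf R.$$
Every left side of (S1)–(S4) has a busy middle vertex, so it lies within one excursion. Every excursion contains exactly one such left side. Rewriting terminates, because machine steps increase $t$ and sweeping steps shorten the excursion.

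Each excursion therefore has a unique normal form, which is zero or a signed $\mathsf I$-path. The multiplicative extension of this normal form is invariant under (S1)–(S4) in every context. Hence the $\mathsf I$-paths form a basis between idle vertices.

**The effect of (S5).** In a path between idle vertices, an instance of (S5) necessarily has $\mathsf L_4\cdots\mathsf L_{\ell-1}$ on its left and $\mathsf R_{\ell+2}\cdots\mathsf R_{2\ell-3}$ on its right. It thus comes with a complete tape.

If this tape is not of the form $a0^6b$ with $a,b\in\{0,1\}^s$, both sides have normal form zero. On the left a sweep meets a forbidden symbol, and on the right the machine rejects. Otherwise the two normal forms are the $\mathsf I$-path spelling $a0^6b$ and the corresponding encoding of $\Phi(ab)$. So (S5) imposes exactly the relations of $D$ on consecutive complete data zones.

Take $o_{-3},\dots,o_3$ as gates. For $m\ge1$, the $\mathsf I$-paths from a gate $o_i$ to a gate $o_j$ that cross $m$ data zones correspond bijectively to words of length $m$ in the letters of $D$. For $m=0$ there is one such path if $i\le j$, and none otherwise. Reading the data therefore gives an injective homomorphism
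$$\pi:eAe\to\operatorname{Mat}_7(D)$$
with the triangularity required in Lemma 2. It identifies $o_0A_{m\ell}o_0$ with $D_m$, which proves (a).

**Windows.** A *block* is a path of length $\ell$ starting at a position congruent to $0$ modulo $\ell$. We claim that the first four or the last four vertices of a block are gates.

Suppose that one of the first four is busy. It is then $\lambda_j$ or $\rho_j$ with $\ell\le j\le\ell+3$. By the table, the path stays busy until it reaches $\rho_{2\ell-3}=o_{-3}$. Only $\mathsf I$-arrows leave $o_{-3},o_{-2},o_{-1}$, so the last four vertices are gates. This proves the claim.

Thus every path of length at least $2\ell+1$ has a 4-window. So does every path crossing three complete data zones. Lemma 2, with $d=4$ and $d'=2$, gives (c).

**Growth.** Every path either has length at most $3\ell$, or is a gate-to-gate path with a prefix and a suffix of length at most $3\ell$. There are $2^{O(s)}$ paths of length at most $3\ell$. Indeed, there are $O(s)$ starting vertices, boundedly many head arrows in such a path with $O(\tau)$ choices each, and boundedly many choices for each other arrow. The gate-to-gate paths of length at most $n$ span a space of dimension at most $49\gamma_D(n)$. This proves (b). ∎

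## 7. Proof of Theorem A

Put
$$T_k=k!,\qquad s_k=(k+1)!,\qquad\tau_k=s_k^{\,k}.$$
For an arbitrary machine $\mathcal M$ and $k\ge2$, define
$$A_k=\operatorname{Sim}(\mathcal M,s_k,\tau_k),\qquad D_k=P_{T_k}\star A_{k+1}^\flat.$$
These definitions are not recursive. Each quiver and rule is given explicitly by $k$ and the transition table of $\mathcal M$, and is independent of $K$.

An arrow of $D_k$ is a record consisting of a type tag, a height, and at most one of the following lists:

* a height vector, colour and letter of the delay, using $O(T_k)$ bits;
* a height, colour, letter and label of the alternator, using $O(\log T_k)$ bits;
* the parameters $j,g,q,t$ of an arrow of $A_{k+1}$, using $O(k^2\log k)+O_{\mathcal M}(1)$ bits.

For $k$ large in terms of $\mathcal M$, encode these records in $\{0,1\}^{s_k}$, using fixed-width binary fields padded with zeros. Let $\widetilde D_k$ be $D_k^\flat$ with the unused strings added as letters whose products with all letters vanish. This adds only a zero-multiplication direct summand to the positive part, in degree one and of dimension at most $2^{s_k}$. It does not affect the property of being $(r,d)$-nil.

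**Lemma 7.** *There is a machine $\mathcal M$ that, for all sufficiently large $k$, computes the rule of its own algebra $\widetilde D_k$ in time $\tau_k$.*

*Proof.* Given a description of any machine and an input $a0^6b$, the rule of the corresponding $\widetilde D_k$ can be evaluated as follows. Recover $k$ from the input length. Check the format, decode the two records, and check that they are composable arrows. Then apply the appropriate case of §§4–6.

Each case involves only comparing and copying fields, changing integers or coordinates of height vectors by one, and looking up a transition in the given table. In particular, on two arrows of the delay, the rule either tests whether letters of one colour are consecutive, or interchanges different colours when the new intermediate height vector is allowed. The described machine is never run.

For $k$ large in terms of the description, this algorithm takes polynomial time and space $O(s_k)$, with absolute constants. Using several tracks and a larger tape alphabet, it can be implemented in polynomial time by a machine in our sense, with the description supplied on a second track.

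Now apply the usual proof of Kleene's recursion theorem. Given a description $u$ of a machine that expects a string on a second track, let $\operatorname{diag}(u)$ be the following machine. It first scans its input and rejects if the input is not binary. Otherwise it writes $u$ on the second track, returns to the starting cell, and behaves as the machine described by $u$.

Let $u_0$ describe a machine that reads $u$ from the second track, replaces it by a description of $\operatorname{diag}(u)$, and runs the algorithm above. Then $\mathcal M=\operatorname{diag}(u_0)$ runs that algorithm on its own description. Producing this description takes bounded space, so it fits on the tape for large $k$. The total time is $s_k^{O(1)}$, which is at most $\tau_k$ for large $k$. ∎

Fix this machine. Choose $k_0$ so that Lemma 7 and the inequality $\tau_k\le2^{s_k}$ hold for all $k\ge k_0$. Put
$$A=A_{k_0}^\flat.$$
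This is a one-vertex rule algebra, so it has a finite presentation of the stated form, independent of $K$. For every $k\ge k_0$, Proposition 5 relates $D_k$ to $A_{k+1}$, and Proposition 6 relates $A_k$ to $\widetilde D_k$.

**Infinite dimension.** By Propositions 5(a) and 6(a), $(A_{k+1})_m\ne0$ implies $(A_k)_{2m}\ne0$. Every $A_k$ is nonzero in degree one, since its relations are quadratic. Descending from level $k_0+j$ shows that $A$ is nonzero in degree $2^j$, for every $j$.

**Nilpotence.** Given $r$, put $r_k=42^{k-k_0}r$. Choose $k\ge k_0$ with
$$k!>2000(7r_k)^2+2.$$
By Proposition 5(d), $D_k$ is $(7r_k,2)$-nil. By Proposition 6(c), $A_k$ is $(r_k,4)$-nil.

Propositions 5(c) and 6(c) show that if $A_{j+1}$ is $(r_{j+1},4)$-nil, then $A_j$ is $(r_j,4)$-nil. Descending to $k_0$, we find that $A$ is $(r,4)$-nil. Since $r$ was arbitrary, Lemma 1 gives property 2.

**Growth.** Let $\Lambda_k\ge2^{T_k^2}$ be the value of $\Lambda$ for the clock $P_{T_k}$, and define
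$$\theta_k(x)=\max_{0\le n\le x}\frac{\gamma_{A_k}(n)}{(n+1)^2}.$$
Since $s_k=O(T_k\log T_k)$, Propositions 5(b) and 6(b) give
$$\gamma_{A_k}(n)\le2^{O(T_k\log T_k)}\min(n+1,\Lambda_k)^2\,\gamma_{A_{k+1}}(n/\Lambda_k+3).$$
Also $\min(n+1,\Lambda_k)\,(n/\Lambda_k+4)\le5(n+1)$. Hence
$$\theta_k(x)\le2^{O(T_k\log T_k)}\,\theta_{k+1}(x/\Lambda_k+3), \tag{3}$$
uniformly in $k$ and $x$.

For large $n$, let $k$ be least with $2^{T_k^2}\ge n$. Apply (3) at the levels $j=k_0,\dots,k$. Use $n/\Lambda_j+3\le n$ for $j<k$, and $n/\Lambda_k+3\le4$ at the last level. The algebra $A_{k+1}$ has at most $2^{s_k}$ arrows, so $\theta_{k+1}(4)\le2^{O(s_k)}$. Therefore
$$\log\theta_{k_0}(n)=O\Bigl(\sum_{j\le k}T_j\log T_j\Bigr)=O(T_k\log T_k).$$
By minimality, $T_{k-1}<\sqrt{\log n}$. So $k=O(\log\log n)$ and $T_k<k\sqrt{\log n}$. It follows that
$$\gamma_A(n)\le n^2\,2^{O(\sqrt{\log n}\,(\log\log n)^2)}.$$
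Thus $\operatorname{GKdim}A\le2$. Equality follows from the lower bound recalled in §1. ∎
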